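\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}

\title{Ulam's problem in celestial mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A light body can gain energy by passing close to a component of a double star.
The gravitational form of Ulam's problem is whether repeated encounters can make its speed arbitrarily large.
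We prove that they cannot. Along every solution of the spatial elliptic restricted three-body problem
with eccentricity $e$, the speeds at any two moments satisfy $v(t_1)\le\frac{1+e}{1-e}\,v(t_0)+C$,
and the factor is optimal. For $e>0$ and bounded initial speed the estimate persists in the nonrestricted problem
with a small third mass, so equipartition of energy is never reached.
The proof combines hyperbolicity of near collision trajectories with Moser's invariant curve theorem.
\end{abstract}

\section{Introduction}

\subsection{A double star and a light body}

Consider three point masses in $\R^3$ which attract each other by Newton's law with gravitational constant 1.
Two of them, the stars, have masses $m_1,m_2>0$, where $m_1+m_2=1$. The third has a small mass $m\ge0$.
Let $x_1,x_2,x$ be their positions relative to the center of mass of the stars, and let $y=x_2-x_1$.
Then $x_1=-m_2y$, $x_2=m_1y$, and
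\begin{equation}\label{eq:Newton}
\begin{aligned}
\ddot x&=-(1+m)\sum_{i=1}^2 m_i\frac{x-x_i}{|x-x_i|^3},\\
\ddot y&=-\frac{y}{|y|^3}+m\left(\frac{x-x_2}{|x-x_2|^3}-\frac{x-x_1}{|x-x_1|^3}\right).
\end{aligned}
\end{equation}
The energy and the angular momentum are
\begin{align*}
H&=m_1m_2\left(\frac{|\dot y|^2}2-\frac1{|y|}\right)
 +m\bigg(\frac{|\dot x|^2}{2(1+m)}-\sum_{i=1}^2\frac{m_i}{|x-x_i|}\bigg),\\
G&=m_1m_2\,y\times\dot y+\frac m{1+m}\,x\times\dot x .
\end{align*}
Let $\ee_1,\ee_2,\ee_3$ be the standard basis. A rotation and a scaling bring any $G\ne0$ to the vector $m_1m_2\ee_3$.
We study the integral manifolds
\begin{equation}\label{eq:level}
G=m_1m_2\,\ee_3,\qquad H=-\frac12m_1m_2(1-e^2),\qquad 0\le e<1.
\end{equation}
For $m=0$ the vector $y(t)$ describes an ellipse of eccentricity $e$, and we have the elliptic restricted problem.
The ratio of the largest and the smallest distance between the stars is then
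$$
\kappa(e)=\frac{1+e}{1-e}.
$$
For $m>0$ the number $e$ just labels the integral manifold.
Triple collisions do not occur since $G\ne0$ (Sundman's theorem, see \cite{Marchal}).
Solutions are continued through double collisions by the usual regularization.

Close to a star, $|\dot x|$ is large for a trivial reason, and the body loses this speed on its way out.
So inside the disjoint balls $|x-x_i|<|y|/2$ we use the Kepler energy
$$
h_i=\frac12|\dot x-\dot x_i|^2-\frac{m_i+m}{|x-x_i|},
$$
which is continuous at collisions. We define the {\em speed} of the light body by
\begin{equation}\label{eq:v}
v=\begin{cases}\sqrt{2\max(h_i,0)}&\mbox{if }|x-x_i|<|y|/2,\\ |\dot x|&\mbox{outside the two balls.}\end{cases}
\end{equation}

\begin{rem}
The function $v$ has jumps on the boundaries of the balls, but they are bounded (Lemma \ref{lem:apriori}).
A bounded change of $v$ affects only the additive constants in our results.
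\end{rem}

\subsection{Ulam's problem}

A near collision turns the velocity of the light body relative to a star without changing its length.
Since the star moves, the speed in the inertial frame may increase, as in Fermi's mechanism for the acceleration
of cosmic rays \cite{Fermi}. Ulam \cite{Ulam58,Ulam61} raised the question whether encounters with moving heavy bodies
can give a light body an arbitrarily large velocity. The simplest gravitational system for which this can be asked is a double star.
It was proposed as an accelerator by Dyson \cite{Dyson}, and slingshots in binaries are still discussed in astrophysics,
see e.g.\ \cite{Zhang,AR}.

Statistical reasoning suggests a positive answer. Equipartition of energy would give the light body a speed of order $m^{-1/2}$,
and for $e>0$ the conservation laws allow such speeds. Moreover there is an evident way to gain energy:
the body can bounce between the stars while they approach each other.

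We show that the answer is negative, for all solutions and for all time. Bouncing multiplies the speed by at most $\kappa(e)$,
up to an additive constant, and the gains made in different periods of the binary cannot be accumulated.
The statements are in section \ref{sec:main}.

\subsection{Examples}

1. The circular restricted problem: $m=e=0$. The Jacobi integral bounds the energy of the light body in terms of its angular momentum,
which near the stars is at most of order $1+v$. Thus the speed is bounded for an elementary reason. For $e>0$ this integral is lost.

2. The Fermi--Ulam model. Ulam \cite{Ulam61} studied a ball moving on a line between a fixed wall and a periodically oscillating wall.
If the motion of the wall is smooth enough, the velocity of the ball is bounded. This was proved by Pustyl'nikov \cite{Pust},
see also \cite{LL}. For nonsmooth motions there can be unbounded orbits \cite{Zhar,DD,DZ}.
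The bounds of \cite{Pust,LL} are the closest earlier results, and they depend on the low dimension:
the model is a map of a cylinder, and the cylinder is divided by invariant curves.

3. The elliptic restricted problem: $m=0$, $e>0$. The extended phase space has dimension 7, or 5 in the planar case,
and KAM tori do not divide it. In fact there are trajectories with a large drift of the Jacobi function,
both near collisions \cite{Bol06} and near parabolic infinity \cite{DKRS}. These results give no upper bound for the speed.
Gelfreich and Turaev \cite{GT} obtained unbounded energy growth for slowly varying systems with chaotic frozen dynamics.
Their mechanism is absent here, because the problem of two fixed centers is integrable.
We know of no earlier upper bound for $e>0$, even in the plane.

4. The nonrestricted problem: $m>0$. After reduction it has 4 degrees of freedom.
The classical restrictions valid for all solutions, such as Sundman's inequality and Hill stability \cite{Marchal},
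are consequences of the first integrals. The restriction found below is not of this kind.
It forbids transitions between states which the integrals do not separate.

\section{Bounds for the speed}\label{sec:main}

\subsection{Main results}

The masses $m_1,m_2$ are arbitrary and fixed.

\begin{thm}\label{thm:restr}
Let $m=0$ and $0\le e<1$. There is a constant $C$ such that every solution of (\ref{eq:Newton})--(\ref{eq:level}) satisfies
$$
v(t_1)\le\kappa(e)\,v(t_0)+C\qquad\mbox{for all }t_0,t_1 .
$$
\end{thm}

In particular the speed is bounded along every solution. A body which was once a satellite of a star ($v=0$) cannot be
ejected with a speed above $C$, and a body which arrives with a speed above $C$ never becomes a satellite.

The factor $\kappa(e)$ cannot be decreased.

\begin{thm}\label{thm:sharp}
Let $m=0$, $0\le e<1$ and $\kappa(e)^{-1}\le\sigma\le\kappa(e)$. There is a sequence of collision free solutions which come from infinity
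and go to infinity with limit speeds $v(-\infty)$ and $v(+\infty)$ such that
$$
v(-\infty)\to\infty,\qquad v(+\infty)/v(-\infty)\to\sigma .
$$
\end{thm}

Next we let the light body act on the stars.

\begin{thm}\label{thm:full}
Let $0<e_0<1$. There is a constant $C$ with the following property. For any $V\ge0$ there is $m_0>0$ such that,
if $0<m<m_0$ and $|e-e_0|<m_0$, then every solution of (\ref{eq:Newton})--(\ref{eq:level}) with $v\le V$ at some moment satisfies
$$
v(t)\le\kappa(e_0)V+C\qquad\mbox{for all }t .
$$
\end{thm}

Thus a body which starts with a bounded speed can carry away only a fraction $O(m)$ of the binding energy of the stars.

\begin{rem}
The constants are not computed, and $m_0$ depends on $V$. The case $e_0=0$ is excluded from Theorem \ref{thm:full}
because the integrals $H,G$ are dependent on circular motions.
\end{rem}

\subsection{A barrier in the phase space}

Let $m=0$, and let $\theta\in\T=\R/2\pi\Z$ be the true anomaly of the stars. Then
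$$
y=\rho\calR_\theta\ee_1,\qquad \rho=\frac1{1+e\cos\theta},\qquad \dot\theta=\rho^{-2},
$$
where $\calR_\theta$ is the rotation about $\ee_3$. In the pulsating coordinates $q$, defined by $x=\rho\calR_\theta q$,
the stars rest at the points $a_1=-m_2\ee_1$ and $a_2=m_1\ee_1$. We have
\begin{equation}\label{eq:xdot}
\dot x=\rho^{-1}\calR_\theta\left(\frac{dq}{d\theta}+\ee_3\times q+\frac{\rho_\theta}\rho\, q\right),
\end{equation}
and the equation of motion is (see \cite{Szeb})
$$
\frac{d^2q}{d\theta^2}+2\ee_3\times\frac{dq}{d\theta}=\nabla U,\qquad
U=\rho\bigg(\frac{|q|^2}2+\sum_{i=1}^2\frac{m_i}{|q-a_i|}\bigg)-\frac{q_3^2}2 .
$$
To study speeds of order $1/\eps$, we introduce the fast time $s$, $d\theta=\eps\,ds$, and set
$$
w=\frac{dq}{ds},\qquad E=\frac12|w|^2-\eps^2U .
$$
Then
\begin{equation}\label{eq:fast}
\frac{dw}{ds}=\eps^2\nabla U-2\eps\,\ee_3\times w,\qquad \frac{dE}{ds}=-\eps^3\partial_\theta U .
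\end{equation}
Trajectories are tangent to the kernel of the form
\begin{equation}\label{eq:form}
\omega=d\lambda,\qquad\lambda=\langle\eps w+\eps^2\ee_3\times q,dq\rangle-E\,d\theta .
\end{equation}

Let $\calM$ be the regularized extended phase space; its construction is recalled in section \ref{sec:reg}.
This is a 7-dimensional manifold in which collisions form a submanifold of codimension 3.
The functions $q,\theta,E$ and the form $\lambda$ are smooth on $\calM$. The vector field of (\ref{eq:Newton}), multiplied by
$|x-x_1||x-x_2|$, extends to a smooth nonvanishing field $\calV$ on $\calM$. For $R\ge2$ the set
$$
\calK=\{|q|\le R+1,\ 1/3\le E\le3\}\subset\calM
$$
is compact. Theorems \ref{thm:restr} and \ref{thm:full} will be deduced from the next statement.

\begin{thm}\label{thm:barrier}
For any $e\in[0,1)$ and $R\ge2$ there exist $K,\eps_0>0$ such that for $0<\eps<\eps_0$:
\begin{itemize}
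\item No trajectory arc of $\calV$ lying in $\{|q|\le R\}$ joins the sets $\{E\le1-K\eps\}$ and $\{E\ge1+K\eps\}$.
\item For fixed $\eps$, the same is true for any vector field $\tilde\calV$ lying in the kernel of an exact 2-form $\tilde\omega$,
provided that $\tilde\calV,\tilde\omega$ are defined near $\calK$ and are sufficiently $C^\infty$ close to $\calV,\omega$ on $\calK$.
\end{itemize}
\end{thm}

The reason is as follows. In (\ref{eq:fast}) the stars have masses of order $\eps^2$, so a fast body can stay near them only
by bouncing almost along the segment $a_1a_2$. The bouncing is strongly hyperbolic in all directions except $\theta$ and $E$.
The trajectories which bounce forever form a cylinder with invariant curves. Any other bouncing trajectory follows one of them
with an error which does not depend on the number of bounces.

Replacing near collisions with small masses by reflections from thin scatterers, and estimating the passage in regularizing variables,
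is the method of Bolotin, MacKay and Negrini \cite{BM,BN,Bol17}. Their theorems produce trajectories near given nondegenerate collision chains.
Here we must account for all trajectories and control many derivatives in the neutral directions,
so we prove the required passage estimate (Theorem \ref{thm:pass}) directly.

\section{Proofs}

Until section \ref{sec:rest}, $e$ and $R$ are fixed and $\eps$ is small. The letter $C$ and the symbol $O(\cdot)$ involve constants independent of $\eps$. Put
$$
\gamma=\eps|\ln\eps| .
$$
We write $f=\calO(\gamma)$ if for each $l$ there is $C_l$ such that $f$ is of class $C^l$ and $\|f\|_{C^l}\le C_l\gamma$
for all sufficiently small $\eps$. Similarly for $\calO(1)$. Only finitely many $l$ will be needed.

\subsection{Local passage}

Let $\{i,j\}=\{1,2\}$. We set
$$
z=q-a_i,\qquad r=|z|,\qquad U=\frac\alpha r+W,\qquad\alpha=m_i\rho(\theta).
$$
The function $W$ is smooth for $q\ne a_j$. Let $B_1,B_2$ be the closed balls of radius $1/20$ with centers $a_1,a_2$.

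\begin{lem}\label{lem:convex}
On a trajectory arc in $\calK$ which avoids the interior of $B_j$ we have
\begin{equation}\label{eq:convex}
\frac{d^2r^2}{ds^2}\ge\frac{1+|w|^2}2 .
\end{equation}
The duration of the arc and the integral $\int|w|^2ds$ are $O(1)$, and $E$ changes by $O(\eps)$.
\end{lem}

\begin{proof}
Since $\eps^2\alpha/r=|w|^2/2-E+O(\eps^2)$, equation (\ref{eq:fast}) gives
$$
\frac12\frac{d^2r^2}{ds^2}=\frac12|w|^2+E+O(\eps)(1+|w|),\qquad\left|\frac{dE}{ds}\right|\le C\eps(1+|w|^2).
$$
This implies (\ref{eq:convex}). The derivative $dr^2/ds=2\langle z,w\rangle$ is bounded, and it is continuous at collisions.
It remains to integrate (\ref{eq:convex}).
\end{proof}

A {\em pericenter} at $a_i$ is a point of $\calM$ with $r<1/4$, $1/2<E<2$ and $\langle z,w\rangle=0$. Collisions are included.
To a pericenter we assign the unit vectors
\begin{equation}\label{eq:npm}
n_\pm=\frac{-(|w|^2-2E)\,z/r\pm2\sqrt{2E}\,w}{|w|^2+2E}.
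\end{equation}
They are the directions of the asymptotes of the Kepler hyperbola with the data $z,w,E$.
They extend smoothly to collisions, where $n_-=n_+$. For $r\le1/4$ the function $rU$ lies between two positive constants, and
\begin{equation}\label{eq:sum}
|n_-+n_+|=\frac{2\eps^2U}{2E+\eps^2U}.
\end{equation}

\begin{thm}\label{thm:pass}
Fix $\delta>0$. For small $\eps$:
\begin{itemize}
\item The pericenters at $a_i$ with $|n_-+n_+|>\delta$ form a hypersurface transverse to the flow.
The map $(\theta,E,n_-,n_+)$ is a diffeomorphism of this hypersurface onto the set $1/2<E<2$, $|n_-+n_+|>\delta$ in $\T\times\R\times S^2\times S^2$.
\item For $d\in[1/4,3/4]$ the trajectory of such a pericenter first reaches $r=d$, forward and backward in time, at the states
\begin{equation}\label{eq:pass}
\begin{aligned}
z_\pm&=d\,n_\pm+\calO(\gamma),& w_\pm&=\pm\sqrt{2E}\,n_\pm+\calO(\gamma),\\
\theta_\pm&=\theta\pm\frac{\eps d}{\sqrt{2E}}+\eps\,\calO(\gamma),\qquad& E_\pm&=E+\eps^2\calO(\gamma).
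\end{aligned}
\end{equation}
The errors are regarded as functions of $\theta,E,n_-,n_+,d$.
\end{itemize}
\end{thm}

The proof is in section \ref{sec:reg}. We use the theorem to join pericenters at different stars.

Let $S_i$ be the set of pericenters at $a_i$ for which $n_-$ and $n_+$ are positive multiples of $a_j-a_i+\xi$ and $a_j-a_i+\eta$, where
$\xi,\eta\perp\ee_1$ and $|\xi|,|\eta|<1$. Then $c=(\theta,E)$, $\xi$, $\eta$ are coordinates on $S_i$.

Let $\Pi$ be the plane equidistant from $a_1$ and $a_2$. A state crossing $\Pi$ in a given direction is determined by
$\theta$, $E$, the component $q_\perp$ orthogonal to $\ee_1$, and the slope $w_\perp/|w_1|$.
By (\ref{eq:pass}) and the implicit function theorem, the forward trajectory of $(c,\xi,\eta)\in S_i$ crosses $\Pi$ at the state
\begin{equation}\label{eq:Pi}
\left(\theta+\eps T(E,\eta)+\eps\,\calO(\gamma),\ E+\eps^2\calO(\gamma),\ \frac\eta2+\calO(\gamma),\ \eta+\calO(\gamma)\right),
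\end{equation}
where $T(E,\eta)=\sqrt{1+|\eta|^2}\big/(2\sqrt{2E})$. The backward trajectory of $(\tilde c,\tilde\xi,\tilde\eta)\in S_j$ crosses $\Pi$ at
$$
\bigg(\tilde\theta-\eps T(\tilde E,\tilde\xi)+\eps\,\calO(\gamma),\ \tilde E+\eps^2\calO(\gamma),\ \frac{\tilde\xi}2+\calO(\gamma),\ -\tilde\xi+\calO(\gamma)\bigg).
$$
The two states coincide if and only if a system of the following form is satisfied:
\begin{gather*}
\tilde\xi=\calO(\gamma),\qquad\eta=\calO(\gamma),\qquad\tilde E=E+\eps^2\calO(\gamma),\\
\tilde\theta=\theta+\eps T(E,\eta)+\eps T(\tilde E,\tilde\xi)+\eps\,\calO(\gamma).
\end{gather*}
The right hand sides are a contraction in $(\tilde c,\tilde\xi,\eta)$. Let $D$ be the closed disk of radius $1/2$ in $\ee_1^\perp$. For each
$$
\zeta=(c,\xi,\tilde\eta)\in\calP=\T\times[2/3,3/2]\times D\times D
$$
we obtain a unique solution
\begin{equation}\label{eq:link}
\tilde\xi=X_i(\zeta),\qquad\eta=Y_i(\zeta),\qquad\tilde c=c+Z_i(\zeta),
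\end{equation}
where
\begin{equation}\label{eq:XYZ}
X_i,Y_i=\calO(\gamma),\qquad Z_i=\left(\frac\eps{\sqrt{2E}}+\eps\,\calO(\gamma),\ \eps^2\calO(\gamma)\right).
\end{equation}
We call the corresponding trajectory arc from $S_i$ to $S_j$ the {\em link} with parameter $\zeta$.
By Lemma \ref{lem:convex}, $E$ changes by $O(\eps)$ along a link, and a link meets the closure of $S_1\cup S_2$ only at its ends.
A {\em chain} is a trajectory arc made of consecutive links.

The next lemma says that there is no other way for a fast body to stay near the stars. Let
$$
\calN=\{|q|\le R,\ |E-1|\le1/10\}.
$$

\begin{lem}\label{lem:alt}
There is a constant $C$ such that every point $P\in\calN$ has at least one of the following properties.
\begin{itemize}
\item[(a)] $P$ is an interior point of a finite chain whose links have parameters in the interior of $\calP$.
\item[(b)] In one direction of time the trajectory of $P$ reaches a point with $|q|>R$, and up to that point $|E-E(P)|<C\eps$.
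\end{itemize}
\end{lem}

\begin{proof}
We follow the trajectory while $|q|\le R+1$. By Lemma \ref{lem:convex}, an arc which avoids the interior of one of the balls $B_1,B_2$
has bounded duration, changes $E$ by $O(\eps)$, and meets the other ball along at most one interval.
So either (b) holds, or in each direction of time the trajectory makes at least four visits to the balls, alternately to $B_1$ and $B_2$,
with $E=E(P)+O(\eps)$.

In the second case consider a visit to $B_i$ which is preceded and followed by visits to $B_j$.
During a flight between the balls $w$ is constant up to $O(\eps)$. Hence $w$ makes an angle at most $\arcsin(1/10)+O(\eps)$ with the line $a_1a_2$.
Thus $w$ is nearly reversed during the visit, and changes by at least 2.

The minimal distance $r_0$ during the visit is attained at a pericenter, say at $s=0$. By (\ref{eq:convex}), $r^2\ge r_0^2+s^2/4$.
If $r_0>0$, then (\ref{eq:fast}) and Lemma \ref{lem:convex} show that the change of $w$ is at most $C\eps^2/r_0+C\eps$.
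So $r_0=O(\eps^2)$, and by (\ref{eq:sum}), $|n_-+n_+|$ is bounded away from zero.
We may therefore apply Theorem \ref{thm:pass} with $d=1/4$. It shows that $n_\pm$ are close to the directions of the two flights.
Hence the pericenter lies in $S_i$ and has $|\xi|,|\eta|<1/2$.

The trajectory between two successive pericenters of this kind crosses $\Pi$ once, so it is a link by the uniqueness in (\ref{eq:link}).
There are such pericenters both before and after $P$. This gives (a).
\end{proof}

\subsection{The invariant cylinder}

We number the links of a chain so that the links with even $k$ start on $S_1$. Let $(c_k,\xi_k,\eta_k)$ be the initial point of the $k$-th link.
Its parameter is $\zeta_k=(c_k,\xi_k,\eta_{k+1})$, and
\begin{equation}\label{eq:chain}
c_{k+1}=c_k+Z_k(\zeta_k),\qquad\xi_{k+1}=X_k(\zeta_k),\qquad\eta_{k+1}=Y_{k+1}(\zeta_{k+1}).
\end{equation}
From now on $X_k,Y_k,Z_k$ denote the functions (\ref{eq:link}) for the $k$-th link; they depend only on the parity of $k$.
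We multiply them by a function of $E$ which equals 1 on $[3/4,5/4]$ and has support in $(2/3,3/2)$, and we lift $\theta$ to $\R$.
Then (\ref{eq:chain}) makes sense for all $\zeta_k\in\R^2\times D\times D$. Solutions with $3/4\le E_k\le5/4$ are exactly the chains in this range of $E$.

The following lemma is a normally hyperbolic invariant manifold theorem \cite{HPS} with uniform estimates.
Equations of the form (\ref{eq:chain}) were used for slowly varying systems in \cite{GT}.
We give a proof by the method of weighted norms \cite{VG}.

\begin{lem}\label{lem:cyl}
For small $\eps$:
\begin{itemize}
\item For any $n\ge1$, $c\in\R^2$ and $\xi^*,\eta^*\in D$, system (\ref{eq:chain}) has a unique solution $(\zeta_k)_{|k|\le n}$ with
$c_0=c$, $\xi_{-n}=\xi^*$, $\eta_{n+1}=\eta^*$.
\item For any $c$ it has a unique solution $(\zeta_k(c))_{k\in\Z}$ with $c_0(c)=c$. For fixed $k$, $\partial_c\zeta_k=\calO(1)$.
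\item Any solution $(\zeta_k)_{|k|\le n}$ satisfies
\begin{equation}\label{eq:shadow}
|c_k-c_k(c_0)|\le C\eps,\qquad|k|\le n,
\end{equation}
where $C$ does not depend on $n$.
\end{itemize}
\end{lem}

\begin{proof}
Solutions of the boundary value problem are the fixed points of the map
$$
(\calT\zeta)_k=\big(c+\Sigma_k,\ X_{k-1}(\zeta_{k-1}),\ Y_{k+1}(\zeta_{k+1})\big),\qquad|k|\le n.
$$
Here $X_{-n-1}$ and $Y_{n+1}$ are replaced by $\xi^*$ and $\eta^*$, and
$$
\Sigma_k=\sum_{0\le p<k}Z_p(\zeta_p)\quad\mbox{for }k\ge0,\qquad\Sigma_k=-\sum_{k\le p<0}Z_p(\zeta_p)\quad\mbox{for }k<0.
$$
Fix $l$ and consider the norms
$$
\|\zeta\|_a=\max_k2^{-a|k|}|\zeta_k|,\qquad a=1,\dots,l+2,
$$
where $|\zeta_k|$ is the largest of the lengths of the three components. The first derivatives of $X_k,Y_k,Z_k$ are $O(\gamma)$.
Hence $\|D\calT\|_a\le C2^a\gamma\le1/2$ for all $n$. So there is a unique fixed point, and it is smooth in $c$.

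Differentiating $a$ times with respect to $c$, we get $(I-D\calT)\partial_c^a\zeta=f_a$, where $\|f_1\|_1\le1$.
For $a>1$ the $k$-th component of $f_a$ is a sum of terms indexed by $p$ with $|p|\le|k|+1$.
Each term is a bounded multilinear expression in lower derivatives of $\zeta_p$ of total order $a$.
Induction on $a$ gives $\|f_a\|_a\le C$ and $\|\partial_c^a\zeta\|_a\le C$, uniformly in $n$ and $\eps$.

A change of $\xi^*,\eta^*$ changes $\calT\zeta$ by at most $2^{-n}$ in the norm $\|\cdot\|_1$.
So any two solutions on $|k|\le n$ with the same $c_0$ satisfy
\begin{equation}\label{eq:decay}
|\zeta_k-\tilde\zeta_k|\le2^{1+|k|-n}.
\end{equation}
Therefore the solutions with $\xi^*=\eta^*=0$ converge as $n\to\infty$, and the limit is the only solution on $\Z$ with $c_0=c$.
The bounds for the derivatives up to order $l+1$ pass to the limit. Finally, $DZ_p=O(\eps)$, so by (\ref{eq:decay})
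$$
|c_k-\tilde c_k|\le C\eps\sum_{|p|\le n}2^{1+|p|-n}\le8C\eps .
$$
This proves (\ref{eq:shadow}).
\end{proof}

Put $F(c)=c_2(c)$. By uniqueness, $F$ defines a homeomorphism of the cylinder $\T\times\R$, and $c_{2k}(c)=F^k(c)$ for all $k\in\Z$.
It is the identity outside a compact set, and it changes $E$ by $O(\eps^2\gamma)$. By (\ref{eq:XYZ}), for $|E-1|\le1/10$,
\begin{equation}\label{eq:F}
F(\theta,E)=\left(\theta+\eps\sqrt{2/E}+\eps\,\calO(\gamma),\ E+\eps^2\calO(\gamma)\right).
\end{equation}

\begin{lem}\label{lem:inter}
Let $\Gamma$ be the graph of a continuous function $E(\theta)$, and suppose that the curves $\Gamma,F(\Gamma),\dots,F^N(\Gamma)$
lie in the annulus $|E-1|<1/10$. Then $F^N(\Gamma)$ intersects $\Gamma$.
\end{lem}

\begin{proof}
We may assume that $\Gamma$ is smooth. Let $\iota(c)\in S_1$ be the initial point of the link with parameter $\zeta_0(c)$.
The points $\iota(c)$ and $\iota(F^N(c))$ are joined by a trajectory arc which depends smoothly on $c$.
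The form $\omega$ vanishes on the tube formed by these arcs for $c\in\Gamma$.
So $\iota^*\lambda$ has the same integral over $\Gamma$ and over $F^N(\Gamma)$.

It remains to check that $\iota^*\omega$ is an area form. It does not change if we move $\iota(c)$ along the trajectory to the plane $\Pi$.
There, by (\ref{eq:Pi}) and Lemma \ref{lem:cyl}, $q$ and $w$ are $\calO(1)$ functions of $c$, and $(\theta,E)=c+\eps\,\calO(1)$.
By (\ref{eq:form}), $\iota^*\omega=d\theta\wedge dE+O(\eps)$.
\end{proof}

We will use the small twist theorem of Moser \cite[Theorem 3]{Moser}. {\em There is an integer $l$, and for any $C>0$ there is $\delta>0$,
with the following property. Let
$$
\varphi_1=\varphi+\vartheta\big(a(I)+f(\varphi,I)\big),\qquad I_1=I+\vartheta g(\varphi,I),\qquad0<\vartheta\le1,
$$
be a map defined on $\T\times[-1,1]$ such that every closed graph over $\varphi$ meets its image. If
$$
|a'|\ge1/C,\qquad\|a\|_{C^l}\le C,\qquad\|f\|_{C^l}+\|g\|_{C^l}\le\delta,
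$$
then the map has an invariant closed curve which is a graph over $\varphi$.}

\begin{lem}\label{lem:KAM}
For small $\eps$, no orbit of $F$ meets both $\{E\le1-3\eps\}$ and $\{E\ge1+3\eps\}$.
\end{lem}

\begin{proof}
Put $E=1+\eps J$. For $|J|\le4$ the map (\ref{eq:F}) is
$$
\theta_1=\theta+\eps f_1(\theta)+\eps^2\big(-J/\sqrt2+\calO(\gamma)\big),\qquad J_1=J+\eps f_2(\theta)+\eps^2\calO(\gamma),
$$
where $f_1=\sqrt2+\calO(\gamma)$ and $f_2=\calO(\gamma)$. Define $\Phi,\Psi$ by
$$
f_1\Phi'=\varpi,\qquad f_1\Psi'=f_2-\varpi_1,\qquad\Phi(0)=\Psi(0)=0.
$$
The constants $\varpi,\varpi_1$ are chosen so that $\Phi-\theta$ and $\Psi$ are $2\pi$-periodic. Both of these functions are $\calO(\gamma)$,
and $\varpi=\sqrt2+O(\gamma)$. In the variables $\varphi=\Phi(\theta)$, $I=J-\Psi(\theta)$, Taylor's formula gives
$$
\varphi_1=\varphi+\eps\varpi+\eps^2\big(-I/\sqrt2+\calO(\gamma)\big),\qquad I_1=I+\eps\varpi_1+\eps^2\calO(\gamma).
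$$
By Lemma \ref{lem:inter}, $I_1=I$ at some point of the curve $I=0$. Hence $\eps\varpi_1=O(\eps^2\gamma)$, and this term can be included in the error.

Let $N$ be the integer part of $2\pi/(\eps\varpi)$, and let $\vartheta=N\eps^2$. Then $\vartheta$ is of order $\eps$.
The map $F$ differs from a translation by $\eps^2\calO(1)$. So for $p\le N$ and $|I|\le1$ we have
$F^p=(\varphi+p\eps\varpi,I)+\eps\,\calO(1)$, uniformly in $p$. Adding up the increments, we find that modulo $2\pi$ in $\varphi$
$$
F^N(\varphi,I)=\Big(\varphi+\vartheta\big(a_0-I/\sqrt2+\calO(\gamma)\big),\ I+\vartheta\,\calO(\gamma)\Big).
$$
The constant $a_0=(N\eps\varpi-2\pi)/\vartheta$ is bounded. By Lemma \ref{lem:inter} and Moser's theorem, $F^N$ has an invariant graph in $|J|<2$.
Since $F^N$ is a homeomorphism with compact support, it preserves each of the two components of the complement of this curve.

Fewer than $N$ iterations of $F$ change $J$ by $O(\gamma)$. So an orbit of $F$ meeting $J\le-3$ and $J\ge3$ would contain an orbit of $F^N$
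with points on both sides of the curve, which is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:barrier}}

The constant $K$ will be chosen larger than several constants which do not depend on it. After that we take $\eps$ small, with $K\eps<1/20$.

Suppose that the forbidden arc exists. Shortening it, we may assume that it joins the levels $E=1\pm K\eps$ and stays between them.
Let $C$ be the constant in Lemma \ref{lem:alt}. A point of the arc with $|E-1|\le(K-C)\eps$ cannot have property (b).
Indeed, in both directions of time its trajectory stays in $|q|\le R$ until $E$ has changed by at least $C\eps$.
So all such points have property (a).

Take a subarc which joins the levels $E=1\pm(K-C)\eps$ and stays between them. It is covered by finitely many chains.
Since links meet $S_1\cup S_2$ only at their ends, two links with a common interior point coincide. Hence the subarc is contained in a single chain,
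and we keep only the links which meet it. After removing at most four links at the ends, we can number the remaining ones by $|k|\le n$,
where $n$ is even and the links with even $k$ start on $S_1$.

Along each link $E$ changes by $O(\eps)$. So the chain solves (\ref{eq:chain}), and $E_{-n},E_n$ are $O(\eps)$-close to $1-K\eps$ and $1+K\eps$, in some order.
By (\ref{eq:shadow}), the same is true for the points $F^{-n/2}(c_0)$ and $F^{n/2}(c_0)$. The constants in these estimates are independent of $K$.
For large $K$ this contradicts Lemma \ref{lem:KAM}, and the first statement is proved.

Now fix $\eps$ and perturb $\calV,\omega$, keeping the sections $S_1,S_2$ and their coordinates.
The links form a compact family of arcs in the interior of $\calK$. They are transverse to $S_1\cup S_2$ at the ends and do not meet its closure elsewhere.
Along them the Poincar\'e map $(c,\xi,\eta)\mapsto(\tilde c,\tilde\xi,\tilde\eta)$ has an invertible derivative $\partial\tilde\eta/\partial\eta$,
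the inverse being $\partial Y_i/\partial\tilde\eta$. By the implicit function theorem, $\tilde\calV$ has links for all $\zeta\in\calP$.
They are locally unique and also meet $S_1\cup S_2$ only at their ends. The functions (\ref{eq:link}) change as little as we please in any given $C^l$ norm.
Thus (\ref{eq:XYZ}) and Lemma \ref{lem:cyl} remain valid with the required number of derivatives.

Properties (a) and (b) are open with respect to the point and the vector field. Since $\calN$ is compact, Lemma \ref{lem:alt} remains valid.
By (\ref{eq:decay}) the embedding $\iota$ changes little in $C^0$. It stays bounded in $C^2$, so it changes little in $C^1$.
Hence $\iota^*\tilde\omega$ is an area form, and Lemma \ref{lem:inter} holds with a primitive of $\tilde\omega$ in place of $\lambda$.
Lemma \ref{lem:KAM} and the argument above used nothing else.
\qed

\subsection{Proof of Theorems \ref{thm:restr} and \ref{thm:sharp}}\label{sec:rest}

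We return to the original variables. The next two lemmas hold for $m=0$ and for small $m>0$.
Their constants are uniform in $m$ and in $e$ near a given $e_0\in[0,1)$.

Inside the ball $|x-x_i|<|y|/2$ we use the Jacobi coordinates of the pair formed by the light body and the $i$-th star:
\begin{equation}\label{eq:Jacobi}
\hat x=x-x_i,\qquad\hat y=y+(-1)^i\frac m{m_i+m}\,\hat x .
\end{equation}
With $\mu=mm_i/(m_i+m)$ and $\mu'=m_j(m_i+m)/(1+m)$ we have
\begin{equation}\label{eq:HG}
H=\frac{\mu'}2|\dot{\hat y}|^2-\frac{m_1m_2}{|y|}-\frac{mm_j}{|x-x_j|}+\mu h_i,\qquad
G=\mu'\,\hat y\times\dot{\hat y}+\mu\,\hat x\times\dot{\hat x}.
\end{equation}
Outside the two balls we put $\hat x=x$, $\hat y=y$.

\begin{lem}\label{lem:apriori}
There are constants $L\ge1$ and $C_0$ such that on the manifold (\ref{eq:level}):
\begin{itemize}
\item If $v>0$, then $|y|\le L$.
\item On the spheres $|x-x_i|=|y|/2$ the two expressions (\ref{eq:v}) differ by at most $C_0$.
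\item If $0<v\le V$ and $|x|\le2L$, then
\begin{equation}\label{eq:Kepler}
\hat y\times\dot{\hat y}=\ee_3+O(m),\qquad\frac{|\dot{\hat y}|^2}2-\frac1{|\hat y|}=-\frac{1-e^2}2+O(m),
\end{equation}
with constants depending on $V$.
\end{itemize}
\end{lem}

\begin{proof}
In each of the three regions $|\hat y|=|y|(1+O(m))$. If $v>0$, the integrals give
\begin{gather*}
\frac{|\dot{\hat y}|^2}2-\frac{1+O(m)}{|\hat y|}+\beta v^2=-\frac{1-e^2}2+O(m),\qquad0\le\beta=O(m),\\
\hat y\times\dot{\hat y}=\ee_3+O(m)\big(1+|\hat x\times\dot{\hat x}|\big).
\end{gather*}
Dropping the nonnegative terms in the first equation, we get an upper bound for $|y|$.

If $v\le V$ and $|x|\le2L$, then $|\hat x\times\dot{\hat x}|^2\le V^2|\hat x|^2+2(1+m)|\hat x|$ is bounded. This gives the first relation (\ref{eq:Kepler}).
Then $|\dot{\hat y}|\ge1/(2|\hat y|)$, so the energy equation bounds $|\hat y|$ from below, and the second relation follows.

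On the spheres all mutual distances are comparable to $|y|$. Since $H<0$, we have $|\dot y|^2+m|\dot x|^2\le C/|y|$, and therefore $|G|\le C\sqrt{|y|}$.
Thus $1/|y|$ and $|\dot y|$ are bounded. The two expressions for $v$ differ by at most $|\dot x_i|+2\sqrt{(1+m)/|y|}$.
\end{proof}

\begin{lem}\label{lem:arc}
Let $C_1=C_0+14$, $V_1\ge3$ and $V_2>V_1+2C_1$. Suppose that a solution has $v\le V_1$ at one moment and $v\ge V_2$ at another.
Then it contains an arc on which $|x|\le2L$ and $V_1\le v\le V_2$, with $v\le V_1+C_1$ at one end and $v\ge V_2-C_1$ at the other.
\end{lem}

\begin{proof}
The jumps of $v$ are at most $C_0$. So there is a closed time interval on which $V_1\le v\le V_2$,
with $v\le V_1+C_0+1$ at one end and $v\ge V_2-C_0-1$ at the other. On this interval $|y|\le L$.
At the moments when $|x|\ge2L$ we have $v=|\dot x|$ and
\begin{equation}\label{eq:far}
|\ddot x|\le\frac8{|x|^2},\qquad\frac{d^2}{dt^2}|x|^2\ge2v^2-\frac{16}{|x|}\ge2 .
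\end{equation}
Hence $|x|$ has no interior local maximum above $2L$, and the moments with $|x|\le2L$ form a subinterval, possibly empty.
On each of the at most two remaining intervals, $|x|^2\ge4L^2+(t-t_*)^2$ for some $t_*$. So there $\dot x$ changes by at most
$$
\int_\R\frac{8\,dt}{4L^2+t^2}<13 .
$$
It follows that the subinterval is not empty and gives the required arc.
\end{proof}

Now let $m=0$ and $R=4L+1$. Since $\rho\ge1/2$, the inequality $|x|\le2L$ implies $|q|\le R-1$. We claim that for $|q|\le R$
\begin{equation}\label{eq:compare}
\big|\rho v-\Upsilon\big|\le C_2,\qquad\Upsilon=\eps^{-1}\sqrt{2\max(E,0)} .
\end{equation}
Note that $\Upsilon$ does not depend on $\eps$. Outside the balls the claim follows at once from (\ref{eq:xdot}), because $U$ is bounded there.
In the closed ball around $x_i$, formula (\ref{eq:xdot}) gives
$$
2\rho^2h_i=\left|\frac{dq}{d\theta}+O(r)\right|^2-\frac{2\alpha}r=\frac{2E}{\eps^2}+O\left(1+r\left|\frac{dq}{d\theta}\right|\right)=\frac{2E}{\eps^2}+O(1+\Upsilon).
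$$
This also implies (\ref{eq:compare}). On the boundary spheres the estimate holds for both expressions of $v$.

Let $K,\eps_0$ be the constants of Theorem \ref{thm:barrier}. Given $V\ge0$, put $V_1=V+C_3$, and define $\eps$ and $V_2$ by
\begin{equation}\label{eq:choice}
\frac{V_1+C_1}{1-e}+C_2+2K+1=\frac{\sqrt2}\eps=\frac{V_2-C_1}{1+e}-C_2-2K-1 .
\end{equation}
We fix $C_3\ge3$ so large that $\eps<\eps_0$ for all $V\ge0$. Then $V_2>V_1+2C_1$ and
$$
V_2=\kappa(e)V+C,
$$
where $C$ is independent of $V$.

Suppose that a solution has $v\le V$ at one moment and $v\ge V_2$ at another. Consider the arc from Lemma \ref{lem:arc}.
It lies in $|q|\le R$. Since $(1+e)^{-1}\le\rho\le(1-e)^{-1}$, formulas (\ref{eq:compare}) and (\ref{eq:choice}) give $\Upsilon\le\sqrt2/\eps-2K$
at one end of the arc and $\Upsilon\ge\sqrt2/\eps+2K$ at the other. Hence $E\le1-K\eps$ at the first end and $E\ge1+K\eps$ at the second.
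This contradicts Theorem \ref{thm:barrier}. Theorem \ref{thm:restr} follows by taking $V=v(t_0)$.
\qed

\medskip

To prove Theorem \ref{thm:sharp}, choose $\theta_-<\theta_+$ with $\rho(\theta_-)=\sigma\rho(\theta_+)$.
Let $n$ be the integer part of $(\theta_+-\theta_-)/(\sqrt2\eps)$. Take the solution in the first statement of Lemma \ref{lem:cyl} with
$$
c=\big((\theta_-+\theta_+)/2,\,1\big),\qquad|\xi^*|=|\eta^*|=1/2 .
$$
By (\ref{eq:XYZ}), $E_k=1+O(\eps\gamma)$ and $\theta_{\pm n}=\theta_\pm+O(\gamma)$. In particular the solution is a true chain.

By Theorem \ref{thm:pass}, after the last pericenter the trajectory leaves along a ray which misses the other star by a fixed distance.
So within bounded time $s$ it crosses the sphere $|q|=R$ outwards and transversely, with $|w|=\sqrt2+O(\gamma)$.
At this moment $|x|>2L$, the distance $|x|$ increases, and
$$
|\dot x|=\frac{\sqrt2+O(\gamma)}{\eps\rho(\theta_+)} .
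$$
Estimates (\ref{eq:far}) hold as long as $|\dot x|\ge3$. As in Lemma \ref{lem:arc}, they show that afterwards $|x|\to\infty$ and $\dot x$ converges,
changing by less than 13. The same argument applies in the past, with $\theta_-$ in place of $\theta_+$.
Thus $v(+\infty)/v(-\infty)\to\sigma$ as $\eps\to0$.

Collisions have codimension 3 in $\calM$, so the trajectories containing them form a set of measure zero.
A small perturbation removes collisions and preserves the estimates at the two crossings of $|q|=R$.
\qed

\subsection{Proof of Theorem \ref{thm:full}}

Define $C$, $V_1$, $V_2$ and $\eps$ as in the previous section, with $e=e_0$. They will not depend on $m$.
We show that for $(m,e)$ close to $(0,e_0)$ the reduced three-body problem is one of the perturbations allowed in Theorem \ref{thm:barrier}.

In the coordinates (\ref{eq:Jacobi}) the equations of motion are
$$
\ddot{\hat x}=-(m_i+m)\frac{\hat x}{|\hat x|^3}+f(\hat x,\hat y,m),\qquad\ddot{\hat y}=g(\hat x,\hat y,m),
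$$
where $f,g$ are smooth near $\hat x=0$, $\hat y\ne0$, also at $m=0$. We regularize $\hat x=0$ as in section \ref{sec:reg},
with $h_i$ as the energy variable. We obtain regularized phase spaces over the set $y\ne0$ which form a smooth family in $m$, including $m=0$.
The vector field multiplied by $|x-x_1||x-x_2|$ is smooth on this family. By (\ref{eq:HG}) and (\ref{eq:KS}), so are $H$, $G$ and the Liouville form
$$
\Lambda=m_1m_2\langle\dot y,dy\rangle+\frac m{1+m}\langle\dot x,dx\rangle
=\mu'\langle\dot{\hat y},d\hat y\rangle+\mu\langle\dot{\hat x},d\hat x\rangle .
$$

For $m=0$ the functions $H,G$ depend only on $y,\dot y$. They are independent on the level (\ref{eq:level}) with $e=e_0$,
because the Kepler ellipse is not a circle. Near this level $y$ is almost orthogonal to $\ee_3$.
So we can reduce the rotations about $\ee_3$ by passing to the slice $y_2=0$, $y_1>0$.
Let $\calM_{m,e}$ be the intersection of the level (\ref{eq:level}) with the slice.
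The reduced vector field on $\calM_{m,e}$ is the original one minus a multiple of the generator of rotations.
Both of these fields lie in the kernel of $d\Lambda$ on the level (\ref{eq:level}). Hence the reduced field lies in the kernel of the exact form $d\Lambda|_{\calM_{m,e}}$.

The manifold $\calM_{0,e_0}$ is $\calM$, and the reduced field on it is $\calV$. Let $\calM'\subset\calM$ be a relatively compact open set containing $\calK$
and the compact set where $|q|\le R$ and $V_1/2\le v\le2V_2$ for at least one of the applicable expressions (\ref{eq:v}).
By the implicit function theorem there are embeddings
$$
j_{m,e}:\calM'\to\calM_{m,e},\qquad j_{0,e_0}=\mathrm{id},
$$
which depend smoothly on $(m,e)$ and trivialize the family near $\calM'$. The pullback $\tilde\calV$ of the reduced field tends to $\calV$ as $(m,e)\to(0,e_0)$.

The form $j_{m,e}^*d\Lambda$ vanishes for $m=0$ and any $e$, since then $(y,\dot y)$ runs over a curve on the slice. Therefore
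$$
\tilde\omega=\frac{\eps^2}m\,j_{m,e}^*d\Lambda
$$
extends smoothly to $m=0$. For $m>0$ it is exact and has $\tilde\calV$ in its kernel. Let $\omega_*$ be its value at $(0,e_0)$.
We check that $\omega_*=\omega$.

By continuity, $\calV$ lies in the kernel of $\omega_*$. Consider a hypersurface $\theta=\mathrm{const}$ in $\calM'$, away from collisions, and take $e=e_0$.
For $m=0$ the vectors $y,\dot y$ are constant on it. So for small $m$ their differentials along the hypersurface are $O(m)$, and $d\dot y\wedge dy=O(m^2)$.
Thus $\omega_*=\eps^2d\dot x\wedge dx$ on the hypersurface. By (\ref{eq:xdot}) and (\ref{eq:form}), this is also the restriction of $\omega$.
The hypersurface is transverse to $\calV$, which lies in the kernel of both forms. Hence $\omega_*=\omega$ away from collisions, and so everywhere.

We conclude that Theorem \ref{thm:barrier} applies to $\tilde\calV$ when $m>0$ and $|e-e_0|$ are small.

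Now suppose that a solution has $v\le V$ at one moment and $v\ge V_2$ at another, and take the arc from Lemma \ref{lem:arc}.
On this arc $V_1\le v\le V_2$ and $|x|\le2L$. By (\ref{eq:Kepler}), as $(m,e)\to(0,e_0)$ all states satisfying these inequalities,
taken modulo rotations and in regularized variables, approach a compact subset of $\calM'$ on which $|q|\le R-1$.
So for small $m_0$ the arc lies in $j_{m,e}(\calM')$. Its preimage is a trajectory arc of $\tilde\calV$ in $|q|\le R$,
and (\ref{eq:compare}) holds on it with $C_2+1$ in place of $C_2$. The extra unit was allowed for in (\ref{eq:choice}).
Hence the arc joins $\{E\le1-K\eps\}$ and $\{E\ge1+K\eps\}$, which contradicts Theorem \ref{thm:barrier}.
\qed

\section{Regularization}\label{sec:reg}

It remains to construct $\calM$ and to prove Theorem \ref{thm:pass}. We use the Kustaanheimo--Stiefel transformation \cite{KS}
in quaternion form, see \cite{Wald}.

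\subsection{The regularized flow}

We identify $\R^3$ with the imaginary quaternions, so that $\ee_1,\ee_2,\ee_3$ are the imaginary units.
To a state $(z,w)$ with $z\ne0$ we assign quaternions $u,u'$ such that
$$
z=u\ee_1\bar u,\qquad u'=-\frac12wu\ee_1 .
$$
The pair $(u,u')$ is defined up to right multiplication by $\cos\phi+\ee_1\sin\phi$. We have
\begin{equation}\label{eq:KS}
r=|u|^2,\qquad rw=2u'\ee_1\bar u,\qquad zw=-2u\bar u',\qquad\langle w,dz\rangle=4\langle u',du\rangle .
\end{equation}
In particular $\langle z,w\rangle=2\langle u,u'\rangle$ and $z\times w$ are polynomials in $u,u'$.

Let the prime denote the derivative with respect to the time $s'$ defined by $ds=r\,ds'$.
If $u$ moves with the velocity $u'$ defined above, then $(u\ee_1\bar u)'=rw=z'$, so the relation between $z$ and $u$ is preserved.
We differentiate the formula for $u'$ and use (\ref{eq:fast}) together with $zu\ee_1=-ru$ and $w^2=-|w|^2$. The result is
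\begin{equation}\label{eq:reg}
\begin{gathered}
u''=\frac12(E+\eps^2W)u-\frac12\big(\eps^2r\nabla W-2\eps\,\ee_3\times z'\big)u\ee_1,\\
\theta'=\eps r,\qquad E'=-\eps^3r\,\partial_\theta U ,
\end{gathered}
\end{equation}
where $z'=2u'\ee_1\bar u$. The function $rU=\alpha+|u|^2W$ is smooth, so the system is smooth for $r<1$.
It is considered on the invariant manifold
\begin{equation}\label{eq:constr}
\mathrm{Re}\,(u'\ee_1\bar u)=0,\qquad2|u'|^2-E|u|^2=\eps^2rU .
\end{equation}
Here $u'\ne0$ when $u=0$, so the circle acts freely. Near collisions, $\calM$ is by definition the quotient of (\ref{eq:constr}) by this action.
The properties of $\calM$ stated in section \ref{sec:main} follow from (\ref{eq:KS})--(\ref{eq:constr}).

The same construction can be applied to $x-x_i$ and its velocity, with $h_i$ in place of $E$. For $m=0$ it gives the same manifold $\calM$.
Indeed, by (\ref{eq:xdot}) and (\ref{eq:KS}), the two sets of regularizing variables are locally smooth functions of each other, also at $u=0$.

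\subsection{Proof of Theorem \ref{thm:pass}}

Let $\nu=\sqrt{E/2}$. At a pericenter $u'\ne0$, and we can write
\begin{equation}\label{eq:peri}
u=\eps\beta\,bg,\qquad u'=\eps\beta\nu\,g,\qquad\beta>0,\quad|g|=1 .
\end{equation}
The quaternion $b$ and the unit vector $\nn=g\ee_1\bar g$ are invariant under the circle action.
The condition $\langle u,u'\rangle=0$ means that $b\in\R^3$. Equations (\ref{eq:constr}) become
\begin{equation}\label{eq:beta}
\langle b,\nn\rangle=0,\qquad\beta^2E(1-|b|^2)=rU .
\end{equation}
In particular $|b|<1$. If $r\ne0$, then
$$
\nn=-\frac zr,\qquad b=-\sqrt{2E}\,\frac{z\times w}{r|w|^2},
$$
and (\ref{eq:npm}) takes the form
\begin{equation}\label{eq:nb}
n_\pm=\frac{(1-|b|^2)\nn\pm2b\times\nn}{1+|b|^2}=\frac{(1\pm b)\,\nn\,(1\mp b)}{1+|b|^2}.
\end{equation}
This formula remains valid at collisions, where $b=0$. It defines a diffeomorphism from the set of $(\nn,b)$ with $|\nn|=1$, $b\perp\nn$, $|b|<1$
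onto the set of pairs of unit vectors with $n_-\ne-n_+$. The condition $|n_-+n_+|>\delta$ keeps $|b|$ away from 1.

Then, by (\ref{eq:beta}), $\beta$ lies between two positive constants. The function $rU$ depends on $\beta$ only through $u=O(\eps)$.
So for given $\theta,E,\nn,b$, equation (\ref{eq:beta}) has a unique solution $\beta$, and $\beta=\calO(1)$. Moreover, at a pericenter
$$
\langle u,u'\rangle'=|u'|^2+r\big(E/2+O(\eps)\big)>0 .
$$
This proves the first statement of the theorem.

For the second statement we solve (\ref{eq:reg}) with the initial data (\ref{eq:peri}). The estimates are local in the parameters,
so we may choose $g$ as a smooth function of $\nn$. Let $\theta_0,E_0$ be the initial values, $\nu=\sqrt{E_0/2}$, and $\tau=\nu s'$. Put $E=E_0+\eps^2\chi$.
The first equation (\ref{eq:reg}) becomes
$$
u_{\tau\tau}=u+\eps Qu,
$$
where $Q$ is a real linear operator depending smoothly on $u,u_\tau,\theta,\chi,E_0,\eps$. Define $A,B$ by
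$$
u=\ell(A+B),\qquad u_\tau=\ell(A-B),\qquad\ell=\eps\exp\tau .
$$
Then
\begin{gather*}
A_\tau=\frac\eps2Q(A+B),\qquad B_\tau=-2B-\frac\eps2Q(A+B),\\
\theta_\tau=\frac{\eps r}\nu,\qquad\chi_\tau=-\frac{\eps r\,\partial_\theta U}\nu ,
\end{gather*}
with the initial values
$$
A_0=\frac\beta2(b+1)g,\qquad B_0=\frac\beta2(b-1)g,\qquad\chi_0=0 .
$$
Thus the vector $\Xi=(A,B,\theta,\chi,E_0)$ satisfies an equation
$$
\Xi_\tau=M\Xi+\eps f(\Xi,\ell,\eps),
$$
where $M$ is a constant diagonal matrix with entries $0$ and $-2$, and $f$ is smooth as long as $|u|<1$.

We consider the interval $0\le\tau\le\ln(0.9/(\eps|A_0|))$, whose length is $O(|\ln\eps|)$. On it $\|\exp(\tau M)\|\le1$,
and $\ell$ is bounded together with its derivatives in $\tau$. Variation of constants and Gronwall's inequality give
$$
\Xi(\tau)=\exp(\tau M)\,\Xi(0)+O(\gamma).
$$
In particular $|u|\le0.9+O(\gamma)$, so the solution exists on the whole interval.
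The same argument, applied successively to the variational equations, gives the bound $O(\gamma)$ for the derivatives of the error with respect to the initial data.
The derivatives with respect to $\tau$ are then bounded by means of the equation.

Now let $\ell|A_0|\in[0.4,0.9]$. Then $\exp(-2\tau)=\eps^2/\ell^2$, and we obtain
$$
u=\ell A_0+\calO(\gamma),\qquad u_\tau=\ell A_0+\calO(\gamma),\qquad\chi=\calO(\gamma),
$$
as functions of $\ell$ and the pericenter. Also
$$
\theta-\theta_0=\frac\eps\nu\int_0^\tau\ell^2|A+B|^2\,d\tau=\frac{\eps\ell^2|A_0|^2}{2\nu}+\eps\,\calO(\gamma).
$$
By (\ref{eq:nb}), $A_0\ee_1\bar A_0=|A_0|^2n_+$. So (\ref{eq:KS}) gives
$$
r=\ell^2|A_0|^2+\calO(\gamma),\qquad z=rn_++\calO(\gamma),\qquad w=2\nu n_++\calO(\gamma).
$$
We solve the equation $r=d$ for $\ell$ by the implicit function theorem. Since $2\nu=\sqrt{2E_0}$ and $E=E_0+\eps^2\chi$,
we get (\ref{eq:pass}) with the upper signs. By Lemma \ref{lem:convex}, $r$ increases along the arc, so this is the first moment with $r=d$.

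For negative time we put $\tau=-\nu s'$. This interchanges $A_0$ and $B_0$, and $B_0\ee_1\bar B_0=|B_0|^2n_-$.
The same computation gives (\ref{eq:pass}) with the lower signs.
\qed

\end{document}
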